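\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Commutators in special linear groups over the integers}
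\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the equation $XYX^{-1}Y^{-1}=A$ in integer matrices. It proves that every element of $\SL_n(\Z)$ is a commutator of two elements of $\SL_n(\Z)$, for every $n\ge4$. The proof constructs an affine space of matrices $Z$ for which $Z$ and $A^{-1}Z$ have the same characteristic polynomial. It then finds an integer point of this space at which the ideal of the order $\Z[Z]$ that obstructs integral conjugacy is principal. The result is unconditional. The case $n=3$ is not treated.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{commutator} in a group $G$ is an element $[X,Y]=XYX^{-1}Y^{-1}$ with $X,Y\in G$. The \emph{commutator width} of a perfect group is the least $j$ such that each of its elements is a product of $j$ commutators. This paper determines the commutator width of $\SL_n(\Z)$ for all $n\ge4$.

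\subsection{Background}

R.~C.~Thompson \cite{Th} studied commutators in special linear groups over fields, and Liebeck, O'Brien, Shalev and Tiep \cite{LOST} proved Ore's conjecture that every element of a finite nonabelian simple group is a commutator. The group $\SL_n(\Z)$ is perfect for $n\ge3$, and it has been an open problem whether the same holds there. See Shalev \cite{Sh} for this circle of questions, and Ghosh, Meiri and Sarnak \cite{GMS} for the difficulty of describing commutators in arithmetic groups.

A matrix $A$ is a commutator exactly when some $Z$ is conjugate to $A^{-1}Z$. Over $\Z$, it is not enough that the characteristic polynomials agree. Under the correspondence of Latimer and MacDuffee \cite{LM}, the two matrices define ideal classes of the order $\Z[Z]$, and these classes must coincide.

\subsection{Main result}

\begin{thm}\label{thm:main}
Let $n\ge4$. For every $A\in\SL_n(\Z)$ there are $Z,Y\in\SL_n(\Z)$ with $A=[Z,Y]$.
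\end{thm}

The proof does not bound any class group. We first fix part of the matrix $Z$, in such a way that equality of the two characteristic polynomials becomes a \emph{linear} condition on the remaining entries. Each solution $Z$ comes with a rational conjugator $Y_1$, whose determinant $\delta$ does not depend on $Z$. Put $\theta=Z^{-1}$. We look for an integral conjugator of the form
\begin{equation}\label{eq:Y}
Y=Y_1\,\pi(\theta)^l\,(u'\theta-u)^{-1},
\end{equation}
where $\pi$ is a polynomial of degree one or two and $u,u',l$ are integers. This leads to an interpolation problem for the characteristic polynomial. The compatibility conditions of that problem are congruences. The last one is solved by choosing $l$ as a discrete logarithm.

\subsection{Applications}

The set of commutators in a compact group is closed, and $\SL_n(\Z)$ is dense in $\SL_n(\widehat\Z)$. Theorem~\ref{thm:main} therefore gives the following statement, which contains the case $n\ge4$ of Shalev's conjecture \cite[Conj.~1.3]{Sh}.

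\begin{cor}
For $n\ge4$, every element of $\SL_n(\widehat\Z)$, and of $\SL_n(\Z_p)$ for every prime $p$, is a commutator.
\end{cor}

In topological terms, Theorem~\ref{thm:main} says that for $n\ge4$ every oriented linear $n$-torus bundle over the circle extends to such a bundle over a torus with one boundary component.

\subsection{Prior work}

The bounded generation theorem of Carter and Keller \cite{CK} shows that $\SL_n(\Z)$ has finite commutator width for $n\ge3$. Newman \cite{Ne} obtained a bound of order $\log n$. Dennis and Vaserstein \cite{DV} showed that six commutators suffice for large $n$. The survey \cite[Sec.~6.2]{HSVZ} records the expectation that two suffice. Avni and Meiri \cite{AM} bounded the width of arbitrary words.

Avni, Gelander, Kassabov and Shalev \cite{AGKS} worked over local rings. They showed that a matrix is a commutator if its reduction is nonscalar and the residue field has more than $n+1$ elements. For $n=2$, reciprocity obstructions to the commutator equation over rings $\Z[1/p]$ were found in \cite{GMS}.

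Several ideas used below come from elsewhere. That a characteristic polynomial depends linearly on suitable entries is the basis of pole assignment in control theory \cite{Wo}, and we use the controllability test of Hautus \cite{Ha}. The choice of the vector $w$ in Section~\ref{sec:fam} is the first step of the normal form of Laffey and Reams \cite{LR}, used by them and by Stasinski \cite{St} for additive commutators. Auxiliary primes and high powers occur in \cite{CK}, and primitive roots in the work of Cooke and Weinberger \cite{CW}. We obtain primitive roots by the method of Gupta and Murty \cite{GM} and Heath-Brown \cite{HB}.

\subsection{Contents of the paper}

Section~\ref{sec:fam} constructs the linear families and gives a criterion for a conjugator to be integral. Section~\ref{sec:good} shows that the families are nondegenerate outside codimension two. Section~\ref{sec:local} solves the problem at each prime, in a form suited to approximation. Section~\ref{sec:global} combines the local solutions and proves Theorem~\ref{thm:main}. Section~\ref{sec:final} discusses the limits of the method. Appendix~\ref{app} treats the matrices that differ from a scalar in rank at most one.

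\subsection{Notation}

\begin{itemize}
\item Scalars are identified with scalar matrices, and $L=\Z^n$.
\item Modules and maps keep their names after extension of scalars.
\item For a vector $z$ and a covector $\psi$, the product $z\psi$ is the map $y\mapsto\psi(y)z$.
\item $(\ ,\ )_p$ and $(\ ,\ )_\pp$ are quadratic Hilbert symbols.
\end{itemize}
Outside Appendix~\ref{app}, we fix $n\ge4$ and $A\in\SL_n(\Z)$ with
\begin{equation}\label{eq:rank}
\rank(A-\lambda)\ge2\quad\text{for all }\lambda\in\C .
\end{equation}

\section{Linear families of matrices}\label{sec:fam}

\subsection{Partial matrices}

We use Ekedahl's sieve in the following form; see \cite{Ek} and \cite[Lemmas 20, 21]{PS}.

\begin{lem}\label{lem:sieve}
Let $\mathcal Y$ be a closed subscheme of an affine space over $\Z$ whose generic fiber has codimension at least two. Prescribe a nonempty open real cone, and a nonempty open set of $\Z_p$-points for each of finitely many primes $p$. Suppose that for every other prime some $\F_p$-point lies outside $\mathcal Y$. Then the integer points that lie in the prescribed sets, and avoid $\mathcal Y$ modulo every other prime, have positive lower density. In particular they are Zariski dense.
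\end{lem}

Let $k\ge1$ be the largest integer modulo which $A$ is scalar, and write
\[
A=\omega+kE,\qquad \omega\in\Z .
\]
Then $\omega^n\equiv1\pmod k$, and $E$ is nonscalar modulo every prime. By \eqref{eq:rank} and Lemma~\ref{lem:sieve}, there is $w\in L$ such that $w$ and $w'=Ew$ are independent modulo every prime. We may also require $w\notin(A-\lambda)\C^n$ for each eigenvalue $\lambda$. Put
\[
F=\Z w+\Z w',\qquad M=L/\Z w,\qquad N=L/F,\qquad m=n-2 .
\]
The modules $M$ and $N$ are free of ranks $m+1$ and $m$. Identify $\bigwedge^2F$ with $\Z$ by $w\wedge w'=1$.

The identity and $A$ induce surjections $I,B\colon M\to N$. The map $B$ is not a multiple of $I$. Indeed, $B=\lambda I$ and \eqref{eq:rank} would give $(A-\lambda)\C^n=F\otimes\C$, and this space contains $w$.

\begin{defn}[Partial matrices and their solutions]
A \emph{partial matrix} over a ring $\cO$ is a pair $b=(v,W)$ with $v\in F$ and $W\in\Hom(M,N)$. A \emph{completion} of $b$ is an endomorphism $Z$ of $L$ that satisfies $Zw=v$ and induces $W$. Put
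\[
f(x)=f_Z(x)=\det(1-xZ),\qquad g(x)=g_Z(x)=\det(A-xZ).
\]
A \emph{solution} is a completion with $\det Z=1$ and $f=g$. The set of solutions is denoted $\cS(\cO)$.
\end{defn}

For a map $C\colon M\to N$, let $C^\sharp\in M$ be its vector of signed maximal minors, so that $CC^\sharp=0$. Define
\begin{gather*}
\varphi(x)=(I-xW)^\sharp=\sum_{j=0}^m\varphi_jx^j,\qquad
\varphi'(x)=(B-xW)^\sharp=\sum_{j=0}^m\varphi'_jx^j,\\
\Phi=\det(\varphi_0,\dots,\varphi_m),\quad \Phi'=\det(\varphi'_0,\dots,\varphi'_m),\quad s=w\wedge v,\quad s'=Aw\wedge v .
\end{gather*}
Note that $\varphi_m=\varphi'_m=\pm W^\sharp$. If $\Phi$ is a unit, then $\psi\mapsto\psi\varphi$ identifies $M^*$ with the polynomials of degree at most $m$.

Split $M=\Z w'\oplus N$ and write $W=(W_0,W_1)$ accordingly. Then we have $\varphi=\pm\bigl(\det(1-xW_1),\,x\adj(1-xW_1)W_0\bigr)$, and so
\begin{equation}\label{eq:Phi}
\Phi=\pm\det(W_0,W_1W_0,\dots,W_1^{m-1}W_0).
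\end{equation}
Over an algebraically closed field, this gives Hautus's test:
\begin{equation}\label{eq:hautus}
\Phi=0\iff \kappa W=\lambda\,\kappa I\ \text{ for some scalar $\lambda$ and some }0\ne\kappa\in N^* .
\end{equation}
Equivalently, $\Phi\ne0$ exactly when $W$ and all the maps $I-xW$ are surjective. The same holds for $\Phi'$ and $B$.

\begin{lem}\label{lem:control}
Over any field there is a map $W$ with $\Phi\Phi'\ne0$.
\end{lem}

\begin{proof}
We induct on $m$, for any two surjections $I,B$ from dimension $m+1$ to dimension $m$. The case $m=0$ is trivial. Choose $z\ne0$ with $Iz=Bz$.

Suppose $z'=Iz\ne0$. Apply induction to the induced maps $M/z\to N/z'$. Lift the resulting surjection to a bijection $M/z\to N$, and let $W$ be its composite with $M\to M/z$. Both $I-xW$ and $B-xW$ send $z$ to $z'$ and are surjective modulo $z'$. Hence both are surjective.

Suppose $Iz=0$. Choose any $z'\ne0$, apply induction to $M/z\to N/z'$, and take a lift $W$ with $Wz=z'$. Then $W$ is surjective. The previous argument applies for $x\ne0$, and the case $x=0$ is the hypothesis.
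\end{proof}

\subsection{Linearity}

Let $T$ be an endomorphism of $L$ with $Tw\in F$, inducing $C\colon M\to N$. Laplace expansion gives $\det T=Tw\wedge Tz$, where $z$ is any lift of $C^\sharp$; this fixes the sign in the definition of $C^\sharp$.

The completions of $b$ form an affine space under $\Hom(M,F)$. When $Z$ is replaced by $Z+H$, the polynomials $f$ and $g$ change by
\begin{equation}\label{eq:delta}
\Delta f=-x\,(w-xv)\wedge H\varphi(x),\qquad
\Delta g=-x\,(Aw-xv)\wedge H\varphi'(x).
\end{equation}
Both $f$ and $g$ have constant term $1$ and $x^n$-coefficient $(-1)^n\det Z$. Therefore \emph{$\cS$ is defined by linear equations}.

We record one special case. If $v=aw$ and $H=w\psi_1+w'\psi_2$, then
\begin{equation}\label{eq:split}
\Delta f=-x(1-ax)\,\psi_2\varphi,\qquad\text{and}\qquad \Delta g=kx\,\psi_1\varphi'\ \text{ if }\psi_2=0 .
\end{equation}

\begin{lem}\label{lem:kernel}
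Over a field, suppose $s\Phi\ne0$. Then $\Delta f$ runs over all polynomials of degree at most $n$ with zero constant term. Moreover, $\Delta f=0$ exactly when $H=w\,\kappa W-v\,\kappa I$ with $\kappa\in N^*$. If $s'\Phi'\ne0$, the same holds for $\Delta g$, with kernel $\{Aw\,\kappa W-v\,\kappa B\}$.
\end{lem}

\begin{proof}
For $H=w\psi_1+v\psi_2$ we have $\Delta f=-sx(x\psi_1\varphi+\psi_2\varphi)$. This gives surjectivity, so the kernel has dimension $m$. The listed maps form a space of dimension $m$, and they lie in the kernel because $I\varphi=xW\varphi$.
\end{proof}

\subsection{The conjugating matrix}

Let $b$ be a partial matrix over $\Z$ with $ss'\Phi\Phi'\ne0$, and let $Z$ be a solution over $\Z$ or $\Z_p$. Put $Z'=A^{-1}Z$ and $\theta=Z^{-1}$, so that $f(x)=\det(\theta-x)$. Let $\mathcal K(Z)$ be the matrix with columns $w,Zw,\dots,Z^{n-1}w$.

Write $v=v_1w+sw'$. Then $Z^{j+1}w=v_1Z^jw+sZ^jw'$. Column operations and \eqref{eq:Phi} give $\det\mathcal K(Z)=\pm s^{n-1}\Phi$. The same calculation, with the plane $A^{-1}F$ in place of $F$, gives $\det\mathcal K(Z')=\pm s'^{\,n-1}\Phi'$. The signs do not depend on $b$ or $Z$. Define
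\[
Y_1=\frac{s}{s'}\,\mathcal K(Z')\,\mathcal K(Z)^{-1}.
\]
The matrices $Z$ and $Z'$ have the same characteristic polynomial. Hence
\begin{equation}\label{eq:Y1}
Y_1ZY_1^{-1}=A^{-1}Z,\qquad \det Y_1=\delta:=\pm\frac{s\,\Phi'}{s'\,\Phi}.
\end{equation}

\begin{defn}[Fixed root]
A \emph{fixed root} of $b$ modulo $p$ is a point $x\in\overline\F_p$ at which one of the vectors $w-xv$, $Aw-xv$, $\varphi(x)$, $\varphi'(x)$ vanishes.
\end{defn}

At a fixed root, $1-xZ$ or $A-xZ$ is singular. So a fixed root is a root of $f_Z$ for every solution $Z$.

\begin{prop}\label{prop:integral}
Let $Z\in\cS(\Z_p)$, and let $\zeta\in\Q_p[\theta]$ satisfy $\delta\det\zeta=1$. Then $Y_1\zeta\in\SL_n(\Z_p)$ in each of the following cases.
\begin{enumerate}
\item $p\nmid ss'\Phi\Phi'$, and $\zeta$ is a unit of $\Z_p[\theta]$.
\item Modulo $p$, the polynomial $f$ has a simple root $\rho\in\F_p$, and $b$ has no fixed root other than $\rho$. In the resulting $\theta$-stable decomposition $\Z_p^n=L_0\oplus L_1$, where $L_0$ has rank one and belongs to $\rho$, we have $\zeta L_1=L_1$.
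\end{enumerate}
\end{prop}

\begin{proof}
In case (1) both factors lie in $\GL_n(\Z_p)$. Consider case (2). Suppose a covector $\kappa\ne0$ over $\overline\F_p$ kills $F$ and satisfies $\kappa\theta=x\kappa$. Then $\kappa(I-xW)=0$, so $x=\rho$. By Nakayama's lemma, the projections $w_1,w_1'$ of $w,w'$ to $L_1$ generate $L_1$ over $\Z_p[Z]$.

We have $(Z-v_1)w_1=sw_1'$. If $p\nmid s$, it follows that $w_1$ generates $L_1$. If $p\mid s$, then $1/v_1$ is a fixed root, so $Z-v_1$ is invertible on $L_1$. In both cases $s^{-1}w_1$ generates $L_1$.

Let $L_0'\oplus L_1'$ be the decomposition for $Z'$. In the same way, the projection of $w/s'$ generates $L_1'$ over $\Z_p[Z']$. Since $Y_1(w/s)=w/s'$, we obtain $Y_1\zeta L_1=L_1'$. The matrix $Y_1\zeta$ maps $\Q_pL_0$ to $\Q_pL_0'$ and has determinant one. Hence it also maps $L_0$ onto $L_0'$.
\end{proof}

\section{Good partial matrices}\label{sec:good}

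Let $\cP$ be the affine space of polynomials $1+\cdots+(-1)^nx^n$. Its space of directions $\cP_0$ has basis $x,\dots,x^{n-1}$.

\begin{defn}[Good partial matrix]
A partial matrix over a field is \emph{good} if $v\ne0$, the map $W$ is surjective, and the following hold on the space of those $H$ that preserve $\det Z$: the map $H\mapsto(\Delta f,\Delta g)$ is injective, and $H\mapsto\Delta f-\Delta g$ maps onto $\cP_0$.
\end{defn}

Goodness is an open condition. For a good partial matrix, the completions of determinant one form an affine space of dimension $2n-3$. The map $(f,g)$ embeds this space as a hyperplane in $\cP\times\cP$, transverse to the diagonal. Thus $Z\mapsto f_Z$ identifies $\cS$ with an affine hyperplane of $\cP$. We write its space of directions as $\ker\Lambda$, where $\Lambda$ is a linear form on $\cP_0$. If $b$ is good modulo $p$, the same description holds over $\Z_p$, with $\Lambda$ primitive.

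\begin{prop}\label{prop:good}
\leavevmode
\begin{enumerate}
\item Over a field in which $k\ne0$, suppose that $v$ is a nonzero multiple of $w$ or of $Aw$, and that $\Phi\Phi'\ne0$. Then $(v,W)$ is good.
\item Over $\C$, the partial matrices that are not good form a set of codimension at least two.
\item Some good partial matrix over $\C$ satisfies
\begin{equation}\label{eq:generic}
\Lambda(x)\,\Lambda(x^2)\,\bigl(\Lambda(x)\Lambda(x^3)-\Lambda(x^2)^2\bigr)\ne0 .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}[Proof of (1)]
For $v=aw$ this follows from \eqref{eq:split}. The other case follows because the formulas \eqref{eq:delta} are symmetric in $(w,I)$ and $(Aw,B)$.
\end{proof}

\begin{proof}[Proof of (2)]
Write $v=aw+a'Aw$, so that $s=ka'$ and $s'=-ka$. Put
\[
R=W-aI-a'B,\qquad z=R^\sharp .
\]
The maps $W$ and $R$ are surjective outside codimension two. For $\kappa_0\in N^*$, $\kappa=a\kappa_0$ and $\kappa'=-a'\kappa_0$, we have
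\begin{equation}\label{eq:R}
(w\,\kappa W-v\,\kappa I)-(Aw\,\kappa'W-v\,\kappa'B)=v\,\kappa_0R .
\end{equation}
Conversely, let $aa'\ne0$ and let $W$ be surjective. If $\kappa,\kappa'$ are arbitrary and the left side of \eqref{eq:R} has image in $\C v$, then $(\kappa,\kappa')=(a\kappa_0,-a'\kappa_0)$ for some $\kappa_0$.

\emph{Step 1: good points with $\Phi'=0$.} Choose $\kappa_1$ with $\kappa_1I$ and $\kappa_1B$ independent, and fix $\rho\ne0$. Put $\psi_0=\rho^{-1}\kappa_1B$. In the affine space of maps $W$ with $\kappa_1W=\psi_0$, each of the following open conditions holds somewhere.
\begin{itemize}
\item $\Phi\ne0$. In \eqref{eq:hautus}, the covector $\kappa$ cannot be a multiple of $\kappa_1$. The other pairs $([\kappa],\lambda)$ form a family of dimension $m$, and each imposes $m+1$ independent conditions on $W$.
\item $\kappa_1IW^\sharp\ne0$. Indeed, $\ker W$ can be any line in $\ker\psi_0$.
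\item $\varphi'=(1-x/\rho)\varphi''$, where the coefficients of $\varphi''$ form a basis of $\ker\psi_0$. To see this, apply \eqref{eq:Phi} to the restrictions of $B$ and $W$ to $\ker\psi_0\to\ker\kappa_1$. The restriction of $W$ is arbitrary.
\end{itemize}
Fix $W$ with all three properties, and let $aa'\ne0$. By \eqref{eq:delta}, the map $H\mapsto\Delta g$ has rank $n-1$. Its kernel therefore consists of the maps $Aw\,\kappa'W-v\,\kappa'B+t\,v\psi_0$.

Suppose $\Delta f=\Delta g=0$. Lemma~\ref{lem:kernel} and \eqref{eq:R} give $\kappa_0R=t\psi_0$. For small $v$, the map $R$ is surjective and $\kappa_1Iz\ne0$. The equation $\kappa_1Rz=0$ reads $(1-a'\rho)\psi_0(z)=a\,\kappa_1Iz$, so $\psi_0(z)\ne0$. Hence $t=0$, then $\kappa_0=0$, and so $H=0$.

The image of $(\Delta f,\Delta g)$ in $\cP_0^2$ is thus the hyperplane $\Delta g(\rho)=0$. It follows that $(v,W)$ is good, and that $\Lambda$ is evaluation at $\rho$.

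The hypersurfaces $\Phi=0$ and $\Phi'=0$ are irreducible, since \eqref{eq:hautus} describes each as the image of an irreducible variety. By (1), Step 1 and symmetry, each of the five irreducible hypersurfaces
\[
a=0,\qquad a'=0,\qquad \Phi=0,\qquad \Phi'=0,\qquad s=s'
\]
contains a good point.

\emph{Step 2: other hypersurfaces.} Suppose that $aa'\Phi\Phi'\ne0$ and that $R$ is surjective. Then $(\Delta f,\Delta g)$ is injective, by Lemma~\ref{lem:kernel} and \eqref{eq:R}. Define $T\in\GL(M)$ by $T\varphi'_j=\varphi_j$, and identify $M^*$ with $\cP_0$ by $\psi\mapsto x\psi\varphi'$.

For $H=v\psi$ we get $\Delta f-\Delta g=-\psi(sT-s')$. For $H=a(w\,\kappa_0W-v\,\kappa_0I)$ we get $\Delta f-\Delta g=s'\kappa_0R$, by \eqref{eq:R}. All these maps $H$ preserve the determinant, and the covectors $\kappa_0R$ fill the annihilator of $z$. Hence the point is good unless
\begin{equation}\label{eq:bad}
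(sT-s')z=0 .
\end{equation}

Suppose an irreducible hypersurface contains no good point. It is not one of the five above, so \eqref{eq:bad} holds on it. It is therefore a component of $\det(sT-s')=0$. This equation is nontrivial and homogeneous in $v$, so the hypersurface is stable under $v\mapsto\epsilon v$. Substitute $\epsilon v$ in \eqref{eq:bad}, divide by $\epsilon$, and let $\epsilon\to0$. Then $z\to\pm\varphi_m$, which is a nonzero vector fixed by $T$. We obtain $s=s'$ on the hypersurface, a contradiction.
\end{proof}

\begin{proof}[Proof of (3)]
Take $W$ as in Step 1, and let $b_0=(w/\rho',W)$ with $\rho'\ne0,\rho$. By \eqref{eq:split}, the image of $(\Delta f,\Delta g)$ in $\cP_0^2$ at $b_0$ is cut out by $\Delta f(\rho')=\Delta g(\rho)=0$. As good points tend to $b_0$, every limit of $[\Lambda]$ therefore lies on the projective line through the evaluations $\mathrm{ev}_{\rho'}$ and $\mathrm{ev}_\rho$.

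The set of limits is connected, since the good points in any ball form a connected set. It contains $\mathrm{ev}_{\rho'}$, by (1). It contains $\mathrm{ev}_\rho$, since by Step 1 the point $(v,W)$ is good for generic $v$. So it contains some $c_1\mathrm{ev}_\rho+c_2\mathrm{ev}_{\rho'}$ with $c_1c_2\ne0$ that kills neither $x$ nor $x^2$. For this form, the last factor in \eqref{eq:generic} equals $c_1c_2\rho\rho'(\rho-\rho')^2\ne0$.
\end{proof}

\begin{lem}\label{lem:fixed}
Let $b$ be good modulo $p$. The polynomials $f_Z$ with $Z\in\cS(\F_p)$ have at most one common root $\rho$. If it exists, then $\rho\in\F_p^\times$, and every element of $\cP$ that vanishes at $\rho$ is some $f_Z$. If $p\mid ss'\Phi\Phi'$, then $b$ has a fixed root.
\end{lem}

\begin{proof}
A common root is nonzero, and evaluation at it is proportional to $\Lambda$. Thus $\rho=\Lambda(x^2)/\Lambda(x)$, and the hyperplane is $f(\rho)=0$. The last assertion follows from the definitions and \eqref{eq:hautus}, since $v\ne0$ and $W$ is surjective.
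\end{proof}

\section{Local solutions}\label{sec:local}

\subsection{Admissible pairs}

Define integers $e$ and $\nu$ by
\[
(e,\nu)=
\begin{cases}
(1,2)&\text{if $n$ is odd or $n=4$,}\\
(2,n/2)&\text{if $n\ge6$ is even.}
\end{cases}
\]
Let $l_0\in\widehat\Z$ have component $\nu$ at the primes dividing $\nu$, and component $-1$ at all other primes. Then $l_0\in\nu\widehat\Z^\times$. Also, $l_0-1$ is a unit when $\nu$ is even, and twice a unit when $\nu$ is odd. The power $c^{l_0}$ is defined for $c\in\Z_p^\times$. We put $c^{l_0}=0$ for $c\in p\Z_p$. In both cases it is the limit of $c^l$ as $l\to\infty$ and $l\to l_0$.

\begin{defn}[Admissible pair]
Let $b$ be a partial matrix over $\Z$ that is good over $\Q$ and has $ss'\Phi\Phi'\ne0$. Scale $\Lambda$ to be integral and primitive. Let $\pi\in\Z[x]$ be primitive of degree $e$, with $\pi(0)\ne0$, and positive definite if $e=2$. The pair $(b,\pi)$ is \emph{admissible} if
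\begin{align*}
D&:=\Lambda(x\pi)\Lambda(x^3\pi)-\Lambda(x^2\pi)^2\ne0&&\text{when }n\ge5,\\
D&:=\Lambda(x^2\pi)\ne0\ \text{ and }\ \Lambda(x\pi)=0&&\text{when }n=4 .
\end{align*}
\end{defn}

Let $\beta$ be the leading coefficient of $\pi$, let $d_\pi$ be its discriminant (equal to $1$ if $e=1$), and let $\tau$ be a root. Put $K=\Q(\tau)$. For a solution $Z$, write
\[
c=c(Z)=\det\pi(\theta)=\beta^n\Nm f_Z(\tau).
\]

\begin{lem}[Interpolation]\label{lem:interp}
Let $(b,\pi)$ be admissible. Let $\cO=\Q_p$, or let $\cO=\Z_p$ where $b$ is good modulo $p$ and $p\nmid\beta\pi(0)D$. Let $\alpha\in\cO[x]/(\pi)$. Then some $f_\alpha\in\cP$ has $f_\alpha(\tau)=\alpha$. If $x_0,y\in\cO$ satisfy
\[
y\equiv f_\alpha(x_0)\pmod{x_0\pi(x_0)\cO},
\]
then some $Z\in\cS(\cO)$ has $f_Z(\tau)=\alpha$ and $f_Z(x_0)=y$.
\end{lem}

\begin{proof}
The polynomial $f_\alpha$ exists because $\tau$ is a unit. Adding a multiple of $x\pi$ gives it the value $y$ at $x_0$. To reach the hyperplane of solutions, we add a multiple of $x\pi\cdot(x-x_0)$ or, if $n\ge5$, of $x^2\pi\cdot(x-x_0)$. Since $D$ is a unit, $\Lambda$ takes a unit value on one of these.
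\end{proof}

In particular, $c\ne0$ on a dense subset of $\cS(\Q_p)$.

\begin{defn}[Local solution]\label{defn:local}
Let $u'$ be a positive integer. A \emph{local solution} at $p$ is a pair $(Z_p,x_p)$, with $Z_p\in\cS(\Z_p)$ and $u'x_p\in\Z_p$, such that $x_p\pi(x_p)c\ne0$,
\begin{equation}\label{eq:local}
u'^{\,n}f(x_p)=\delta c^{l_0},
\end{equation}
and one of the following holds.
\begin{itemize}
\item[(A)] $p\nmid ss'\Phi\Phi'c$.
\item[(B)] $p\nmid u'$, and $x_p$ reduces to a simple root $\rho$ of $f$. Modulo $p$, no point other than $\rho$ is a fixed root or a common root of $f$ and $\pi$.
\end{itemize}
\end{defn}

\subsection{Primes of good reduction}

\begin{prop}\label{prop:goodlocal}
Let $(b,\pi)$ be admissible and let $p\ge5$. Suppose that $b$ is good modulo $p$, and that $\pi$ vanishes at the fixed root if there is one. Then a local solution exists for every $u'$ prime to $p$.
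\end{prop}

\begin{proof}
Suppose first that, modulo $p$, all the $f_Z$ vanish at a root $\rho$ of $\pi$. By Lemma~\ref{lem:fixed} we can take
\[
f\equiv(1-x/\rho)h,\qquad h=1+\lambda x^j\pi ,
\]
with $\lambda\ne0$ and $j\ge1$ chosen to give the required leading term. Perturb $Z_p$ so that $c\ne0$, and let $x_p$ be the root of $f$ above $\rho$. Both sides of \eqref{eq:local} vanish, and (B) holds.

Otherwise there is no fixed root, so $p\nmid ss'\Phi\Phi'$. Two proper affine subspaces cannot cover $\cS(\F_p)$, so some solution has $p\nmid c$. Choose a primitive $h\in\Z_p[x]$ of degree at most one with $\Lambda(x\pi h)=0$. Choose $x_p\in\Z_p$ at which $x\pi h$ is a unit; at most four residues are excluded. Adding a multiple of $x\pi h$ to $f$ preserves $c$ and gives $f(x_p)$ any value. So we can satisfy \eqref{eq:local} and (A).
\end{proof}

\subsection{The remaining primes}

\begin{prop}\label{prop:badlocal}
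Let $p$ be a prime. There is a nonempty open set $U_p$ of partial matrices over $\Z_p$ and, if $n\ge5$, a nonempty open set $V_p$ of primitive polynomials of degree at most $e$, with the following property. For every admissible pair lying in these sets, one of the following holds.
\begin{itemize}
\item[(i)] A local solution exists for every $u'$ prime to $p$.
\item[(ii)] A local solution exists whenever $\ord_pu'$ is large enough.
\end{itemize}
\end{prop}

Let $r=\ord_pk$, and let $d$ be the order of $\omega$ modulo $p^r$. Then $d\mid n$, and $d=1$ if $r=0$.

\begin{proof}[Proof of Proposition~\ref{prop:badlocal} for $d=1$]
Take $b_0=(w,W)$ with $p\nmid\Phi\Phi'$, by Lemma~\ref{lem:control}. By \eqref{eq:split}, a choice of $\psi_2$ makes $f$ any element of $\cP$ with $f(1)=0$. Since $A\equiv1\pmod{p^r}$, we have $g-f\in k\cP_0$ over $\Z_p$. A choice of $\psi_1$ then gives $g=f$ without changing $f$.

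The linear equations for $\cS$ have full rank over $\Q_p$ at $b_0$, so their solutions persist under small changes of $b_0$. Hence, on a small neighborhood $U_p$ of $b_0$, every element of $\cP$ over $\F_p$ that vanishes at $1$ is the reduction of some $f_Z$. On $U_p$ the only fixed root is $1$. After shrinking $U_p$ we also have $\ord_ps>r=\ord_ps'$, so that $\ord_p\delta>0$.

Given $(b,\pi)$, take
\[
f\equiv(1-x)\bigl(1+\lambda x^j(1-x)\pi\bigr)
\]
with suitable $\lambda\ne0$ and $j\ge1$, and with $c\ne0$. This is possible because $n\ge e+3$. The right side of \eqref{eq:local} lies in $p\Z_p$. Hensel's lemma gives $x_p\equiv1$ satisfying \eqref{eq:local}, and (B) holds. This proves (i).
\end{proof}

For the rest of this section let $d\ge2$. Write $f=\sum a_jx^j$. Since $g=\det(\omega-xZ+kE)$, we have
\[
g=\sum_j(\omega^{n-j}a_j+kt_j)x^j ,
\]
where $t_j$ is an integer polynomial in $Z$ that is affine on the completions of any $b$. Modulo $p$, it is the coefficient of $x^j$ in $\Tr(E\adj(\omega-xZ))$. Put $k_j=k/(1-\omega^{n-j})$ for $d\nmid j$; then $k_j\in p\Z_p$. The equations for $\cS$ are $a_n=(-1)^n$ and, for $0<j<n$,
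\begin{equation}\label{eq:scalar}
a_j=k_jt_j\quad(d\nmid j),\qquad\qquad t_j=\frac{1-\omega^{n-j}}{k}\,a_j\quad(d\mid j).
\end{equation}
Their coefficients lie in $\Z_p$.

Choose $\sigma\in\Z_p$ and put $E'=E+\sigma$. Choose a basis $e_0=w$, $e_1=E'w$, $e_2,\dots,e_{n-1}$ of $\Z_p^n$. Let $Z_0e_j=e_{j+1}$, where $e_n=(-1)^{n-1}w$. Let $b_0$ be the partial matrix that $Z_0$ completes, and put
\[
z_j=e_{j+1}-E'e_j\in N/pN .
\]
For $b\equiv b_0\pmod p$, the vector $w$ is cyclic modulo $p$ for every completion $Z$ and for $A^{-1}Z$. So $p\nmid ss'\Phi\Phi'$. Modulo $p^r$ we have $Z'\equiv\omega^{-1}Z$ and $s'\equiv\omega s$. Therefore
\begin{equation}\label{eq:deltamod}
\delta\equiv\omega^{-n(n-1)/2}\equiv
\begin{cases}1&(n\text{ odd})\\ \omega^{n/2}&(n\text{ even})\end{cases}
\pmod{p^r}.
\end{equation}

\begin{lem}\label{lem:scalar}
Let $b\equiv b_0\pmod p$.
\begin{enumerate}
\item Modulo $p$, the forms $\Delta a_1,\dots,\Delta a_n$ are independent. Their common kernel is parametrized by $\kappa\in N^*$, and on it $\Delta t_j=\omega^{n-1-j}\kappa(z_j)$ for $0<j<n$.
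\item Let $J\subseteq\{2,\dots,n-2\}$ contain all multiples of $d$ in that range and no two consecutive integers. For a suitable basis, the values $a_j$ $(j\in J,\ d\mid j)$ and $t_j$ $(j\in J,\ d\nmid j)$ can be prescribed arbitrarily in $\Z_p$ on $\cS(\Z_p)$. If $J$ is empty, every basis is suitable.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of (1)]
Apply Lemma~\ref{lem:kernel}. For $H=w\,\kappa W-v\,\kappa I$ we have $Z_0+H=(1+w\kappa)Z_0(1-w\kappa)$. The $n$th power of this matrix $Z$ is scalar, so $\adj(\omega-xZ)=\sum_{j<n}\omega^{n-1-j}x^jZ^j$. Since $\kappa(Ew)=0$, the trace of $EZ^j$ differs from that of $EZ_0^j$ by $\kappa(Z_0^jEw-EZ_0^jw)=\kappa(z_j)$.
\end{proof}

\begin{proof}[Proof of (2)]
Start with any basis. For $j\in J$, add to $e_{j+1}$ a combination of the $e_i$ with $i\in J$. This leaves those $e_i$ unchanged, and gives $z_j$ arbitrary coordinates along them. So the vectors $z_j$ with $j\in J$ can be made independent. By (1), the equations for $\cS$ together with the prescriptions then have linear parts that are independent modulo $p$.
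\end{proof}

Unless stated otherwise, $U_p$ is the residue class of $b_0$. We obtain local solutions of type (A) in two ways.
\begin{itemize}
\item[(I)] Fix $x_p\in\Z_p$ with $x_p\pi(x_p)\ne0$. Suppose that $y=f(x_p)$ is a coordinate on a disc in a line of $\cS(\Z_p)$, and that $c$ is a unit there. Suppose that, for every unit $u'$, the map $y\mapsto\delta u'^{\,-n}c^{l_0}$ is a contraction of the disc into itself. Its fixed point solves \eqref{eq:local}, and (i) holds.
\item[(II)] Suppose that $\delta c^{l_0}$ is the $n$th power of a unit, for some $Z_p$. If $\ord_pu'$ is large, Hensel's lemma gives a unit $u_p$ with $\det(u'\theta-u_p)=\delta c^{l_0}$. Then $x_p=u_p/u'$ is too large to be a root of $\pi$, and (ii) holds.
\end{itemize}
For (I), note that $c\mapsto c^{l_0}$ does not increase distances between congruent units. When $p=2$ and $\nu$ is even, it at least halves them. For (II), note that if $d=n$, then every element of $1+p^r\Z_p$ is an $n$th power, because $(\Z/p^r)^\times$ has an element of order $n\ge4$. If $n$ is even, then $c^{l_0}$ equals $c^{n/2}$ up to an $n$th power.

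\begin{proof}[Proof of Proposition~\ref{prop:badlocal} for $d\ge2$ and $n\ge5$]
\emph{Case $d<n$.} Take $\pi\equiv1\pmod p$ and $x_p=1$. By Lemma~\ref{lem:scalar}(2), there is a line in $\cS(\Z_p)$ along which $a_d$ has unit slope and the other $a_j$ are constant modulo $p$. On it $y=f(1)$ runs over $\Z_p$, and $c\in1+p\Z_p[y]$. Apply (I).

\emph{Case $d=n$ odd.} Take $\pi\equiv1\pmod{p^r}$. Apply \eqref{eq:deltamod} and (II).

\emph{Case $d=n$ even, $p$ odd.} The group $\Z_p^\times/(\Z_p^\times)^n$ is cyclic of order $n$, and $\delta$ has the class of $-1$. If that class is trivial, take $\pi\equiv1\pmod p$ and apply (II). Otherwise (II) applies as soon as $c$ is a nonsquare unit.

Let $n_0$ be the part of $n$ prime to $p$; it divides $p-1$. Modulo $p$, the polynomial $f\equiv1+x^n$ is an odd power of $1+x^{n_0}$. Let $\chi$ be the quadratic character of $\F_{p^2}$. Weil's bound gives
\[
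\Bigl|\sum_{z\in\F_{p^2}}\chi(1+z^{n_0})\Bigr|\le(n_0-1)p<p^2-n_0 .
\]
So some $1+z^{n_0}$ is a nonsquare. Then $z\notin\F_p$, and the norm of $1+z^{n_0}$ is a nonsquare in $\F_p$. Let $\pi$ reduce to the minimal polynomial of $z$.

\emph{Case $d=n$, $p=2$.} Here $n\ge8$ is a power of two, and the $n$th powers of units form $1+4n\Z_2$. We have $4n\mid2^r$ and $\delta\equiv1+2^{r-1}\pmod{2^r}$. For (II) it suffices to have $c\equiv5\pmod8$ when $2^r=4n$, and $c\equiv1\pmod8$ otherwise.

Take $J=\{n/4,n/2,3n/4\}$. Then $\ord_2k_{n/4}=2$, and $8\mid k_j$ for $j\notin J$. By Lemma~\ref{lem:scalar}(2), we can arrange
\[
f\equiv1+4t\,x^{n/4}+x^n\pmod 8
\]
for either $t\in\{0,1\}$. Take $\pi\equiv x^2+x+1\pmod8$. At a primitive cube root of unity, the displayed polynomial equals a root of unity times $1-4t\zeta_3$. Hence $c\equiv1+4t\pmod8$, and both classes occur.
\end{proof}

For $n=4$ the polynomial $\pi$ is determined by $b$, so it has to be controlled through the choice of $U_p$.

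\begin{proof}[Proof of Proposition~\ref{prop:badlocal} for $d\ge2$ and $n=4$]
Write $\pi=\beta x-\beta'$.

\emph{Case $d=2$.} We have $c\equiv\beta^4+a_2\beta^2\beta'^2+\beta'^4\pmod p$, and $a_2$ is free. If $p$ is odd, choose $a_2$ so that $c$ is a nonzero square modulo $p$, and apply (II). If $p=2$, choose a unit $x_p\ne\tau$ and a line along which $a_2$ has unit slope. Where $y=f(x_p)$ is odd, both $a_2$ and $c$ are odd. Apply (I) on the disc $1+2\Z_2$.

\emph{Case $d=4$: preparation.} The directions of $\cS(\Z_p)$ form a free module of rank two, which reduces onto the kernel in Lemma~\ref{lem:scalar}(1). Put $m_i=\Delta t_i\wedge\Delta t_3$ on this module, for $i=1,2$. There is a direction with $\Delta f=k_1m_1x+k_2m_2x^2$. If $(m_1,m_2)\ne(0,0)$, it is a multiple of $x\pi$, and so
\begin{equation}\label{eq:tau}
\tau=-\frac{k_1m_1}{k_2m_2}.
\end{equation}
Up to a common unit, $m_i$ is the $6\times6$ determinant formed by the linear parts of the four equations for $\cS$ and of $t_i,t_3$. With this normalization it is a polynomial in $b$ over $\Z_p$. The proof of Lemma~\ref{lem:scalar}(1) is valid over $\overline\F_p$. Hence, as a function of $(e_2,e_3)$, the reduction of $m_i$ is $\omega^{-i}z_i\wedge z_3$ times a nowhere vanishing function independent of $i$. Here
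\[
z_1=e_2-E'e_1,\qquad z_2=e_3-E'e_2,\qquad z_3=-E'e_3 .
\]
Modulo $p$ there are two possibilities.
\begin{itemize}
\item[(a)] We can choose $e_3$ so that $e_3$ and $Ee_3$ are independent in $N$. Put $\kappa=(\,\cdot\,)\wedge z_3$. Then $\kappa(e_3)\ne0$ and $\kappa(E'e_3)=0$.
\item[(b)] We have $Ez\in F+\F_pz$ for all $z\notin F$. Then $E$ preserves $F$ and is scalar on $N$. By choosing $\sigma$, we make $E'$ act on $N$ by any $\lambda\ne0$ we wish. Then $(z_1,z_2,z_3)=(e_2,\ e_3-\lambda e_2,\ -\lambda e_3)$.
\end{itemize}

\emph{Case $d=4$, $p$ odd.} We claim that $(z_1\wedge z_3)/(z_2\wedge z_3)$ can take any nonzero value. In (b) it equals $-1/\lambda$. In (a), replace $e_2$ by $-e_2$ if necessary, so that $\kappa(z_2)\ne0$. Adding multiples of $e_3$ to $e_2$ then changes $\kappa(z_1)$ freely and preserves $\kappa(z_2)$.

Since $k_1/k_2$ is a unit, \eqref{eq:tau} allows us to arrange $\tau\equiv1\pmod p$. Then $c\equiv2\beta^4$ and $\delta c^2\equiv-4\beta^8=(1+\omega)^4\beta^8$ modulo $p$. Apply (II).

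\emph{Case $d=4$, $p=2$.} Here $r\ge4$ and $\delta\equiv1\pmod8$. Also $\ord_2k_2=1$, and $4$ divides $k_1$ and $k_3$. For $\ord_2x_p=1$ we have
\[
\tfrac18\bigl(f(x_p)-1\bigr)\equiv t_2+\iota t_1\pmod2,\qquad \iota=k_1/4\bmod2 .
\]
Choose the basis so that $z_2+\iota z_1\ne0$. This is automatic in (b). In (a), replacing $e_2$ by $e_2+e_3$ changes this vector by $(E'+\iota)e_3\ne0$, so one of the two choices works. Then $y=f(x_p)$ runs over $1+8\Z_2$ along some line in $\cS(\Z_2)$.

Next we choose $U_2$ inside the residue class of $b_0$ so that $\tau$ is not a unit. If $z_2\wedge z_3\ne0$, as in (b), then $\tau$ is even by \eqref{eq:tau}. Otherwise we are in (a), and $\kappa(E'e_2)=\kappa(e_3)\ne0$. So $z_2\wedge z_3$ has nonzero derivative with respect to $e_2$. By Hensel's lemma, $m_2$ takes every value in $2\Z_2$ on the residue class. If $m_1$ is odd, require $\ord_2m_2>\ord_2k_1$. If $m_1$ is even, require $\ord_2m_2=1$. In both cases $\ord_2\tau\ne0$.

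On $U_2$, exactly one of $\beta,\beta'$ is even. So $c=\sum a_j\beta'^j\beta^{4-j}$ is odd, and its slope along the line is divisible by $8$. Thus $c$ is an affine function of $y$ with integral slope. Apply (I) on the disc $1+8\Z_2$, with $x_p\ne\tau$.
\end{proof}

\section{Global solutions}\label{sec:global}

\subsection{Choice of the family}

Let $S_0$ be the set of primes dividing $6k$. For every $p\notin S_0$ there is a good partial matrix $(w,W)$ modulo $p$ with $\Phi\Phi'\ne0$, by Lemma~\ref{lem:control} and Proposition~\ref{prop:good}(1). Fix a prime $p_*>n$ outside $S_0$. By Proposition~\ref{prop:good} and Lemma~\ref{lem:sieve}, there is a partial matrix $b$ over $\Z$ with the following properties.
\begin{itemize}
\item $b\in U_p$ for $p\in S_0$, and $b$ is good modulo every other prime.
\item $ss'\Phi\Phi'\ne0$, the inequality \eqref{eq:generic} holds, and $\delta<0$.
\item $v\equiv w\pmod{p_*}$ and $\ord_{p_*}\delta=1$.
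\end{itemize}
The condition $\delta<0$ defines a nonempty open cone, since $s/s'$ takes both signs.

If $n=4$, let $\pi$ be a primitive polynomial proportional to $\Lambda(x)x-\Lambda(x^2)$. The pair $(b,\pi)$ is admissible by \eqref{eq:generic}. For $p\notin S_0$, the polynomial $\pi$ vanishes at any fixed root, by the proof of Lemma~\ref{lem:fixed}.

If $n\ge5$, then $D$ is a nonzero polynomial in the coefficients of $\pi$, by \eqref{eq:generic}. Use Lemma~\ref{lem:sieve} to choose an admissible $\pi$ that lies in $V_p$ for $p\in S_0$ and vanishes at the fixed root modulo each other prime dividing $ss'\Phi\Phi'$. If $e=2$, require in particular that $\pi\equiv(x-1)(x-2)\pmod{p_*}$.

Let $u'$ be a high power of the product of those $p\in S_0$ at which we use alternative (ii) of Proposition~\ref{prop:badlocal}. Let $S$ consist of $S_0$ and the primes dividing $ss'\Phi\Phi'\beta\pi(0)d_\pi D$. Propositions~\ref{prop:goodlocal} and~\ref{prop:badlocal} give a local solution $(Z_p,x_p)$ at each $p\in S$. Put
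\[
y_0=\delta u'^{\,-n},\qquad c_p=c(Z_p),\qquad \alpha_p=f_{Z_p}(\tau),\qquad \mu_p=u'(\tau-x_p)/\alpha_p .
\]
The last two are units of $K\otimes\Q_p$.

By Lemma~\ref{lem:interp}, the affine map $Z\mapsto(f_Z(\tau),f_Z(x_p))$ is surjective on $\cS(\Q_p)$. Hence $(x_p,\alpha_p,y_0c_p^{l_0})$ has a neighborhood $\mathcal N_p$ with the following property. For each $(x_0,\alpha,y)\in\mathcal N_p$, some $Z\in\cS(\Z_p)$ satisfies
\begin{equation}\label{eq:near}
Z\equiv Z_p\pmod p,\qquad f_Z(\tau)=\alpha,\qquad f_Z(x_0)=y .
\end{equation}
We shrink $\mathcal N_p$ so that on it $x_0\equiv x_p\pmod p$, and both $x_0/x_p$ and $\alpha/\alpha_p$ are squares.

\subsection{Choice of the interpolation data}

\begin{prop}\label{prop:data}
There are integers $u\ne0$ and $l\ge2$, and an element $\alpha\in K^\times$, such that
\[
x_0=u/u',\qquad c=\beta^n\Nm\alpha,\qquad y=y_0c^l
\]
have the following properties.
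\begin{enumerate}
\item $(x_0,\alpha,y)\in\mathcal N_p$ for all $p\in S$.
\item $y\equiv1\pmod{x_0\Z_p}$ for all $p\notin S$.
\item At each prime $\pp$ of $K$ not above $S$, either $\ord_\pp\alpha=\ord_\pp(\tau-x_0)$, or else $\ord_\pp\alpha=0$ and $y\equiv\alpha\pmod{\tau-x_0}$.
\end{enumerate}
\end{prop}

The proof needs one lemma on primitive roots.

\begin{lem}\label{lem:artin}
Let $16\mid Q$ and $P_1\equiv3\pmod4$, with $P_1(P_1-1)/2$ prime to $Q$. Let $\gamma_1,\dots,\gamma_{10}\in\Q^\times$ be multiplicatively independent. Then there are infinitely many primes $P\equiv P_1\pmod Q$ such that every odd prime factor of $P-1$ exceeds $P^{1/4}$, and some $\gamma_i$ generates $\F_P^\times/\{\pm1\}$.
\end{lem}

\begin{proof}
By \cite[Lemma 1]{HB}, there are $\gg X/(\log X)^2$ primes $P\le X$ in this class for which every odd prime factor of $P-1$ exceeds $P^{1/4}$. For such a prime, $P-1$ has at most three odd prime factors. If no $\gamma_i$ is a generator, then four of the $\gamma_i$ lie in one subgroup of order at most $X^{3/4}$.

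We count these primes as in \cite{GM}. By the pigeonhole principle, $P$ divides the numerator of $\gamma-1$, where $\gamma$ is a nontrivial monomial in four of the $\gamma_i$ with exponents at most $X^{3/16}$ in absolute value. There are $O(X^{3/4})$ such monomials, and each numerator has $O(X^{3/16})$ prime factors. This excludes only $O(X^{15/16})$ primes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:data}]
Put $u_S=\prod_{p\in S}p^{\ord_p(u'x_p)}$. We will take
\begin{equation}\label{eq:ansatz}
u=\varepsilon u_Sq_0P,\qquad \alpha=(u'\tau-u)/\mu .
\end{equation}
Here $\varepsilon=\pm1$, and $q_0,P$ are primes outside $S$. The element $\mu\in K$ will be close to $\mu_p$ for $p\in S$. Away from $S$, its ideal will be a prime $\qq$ of degree one.

\emph{Step 1: the local solution at $p_*$.} This step is needed only when $\nu$ is odd. In that case $n$ is even and $K$ is imaginary quadratic. Put $\eta=\delta u'(\bar\tau-\tau)$, which is a unit away from $S$. We arrange that
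\begin{equation}\label{eq:spin}
\eta/\bar\mu\ \text{ is a square modulo }\qq
\end{equation}
for every $\mu$ as above that is close enough to the $\mu_p$.

Let $q$ be the norm of $\qq$. We have $\bar\mu\equiv\Tr\mu\pmod\qq$, so the quadratic character of $\bar\mu$ modulo $\qq$ is $(\Tr\mu,-d_\pi\Nm\mu)_q$. The corresponding symbol at infinity is trivial. It is also trivial at any odd prime $p\nmid d_\pi$ at which $\mu$ is a unit, because $-d_\pi\Nm\mu$ is a square modulo $p$ whenever $p\mid\Tr\mu$. By the product formulas over $\Q$ and $K$, the character of $\eta/\bar\mu$ modulo $\qq$ equals
\[
\prod_{p\in S}\Bigl[(\Tr\mu_p,-d_\pi\Nm\mu_p)_p\prod_{\pp\mid p}(\eta,\mu_p)_\pp\Bigr].
\]
If $\Tr\mu_p=0$, the second entry of the first symbol is a square, and we read that symbol as $1$.

At $p_*$ we have $f=(1-x/x_p)h$, so $\mu_p=-u'x_p/h(\tau)$. The element $\eta$ has valuation one at both primes above $p_*$. Hence the factor at $p_*$ is the quadratic character of $h(1)h(2)$. By Lemma~\ref{lem:fixed}, the nonzero residues $h(1)$ and $h(2)$ can be chosen freely, and each choice gives a local solution as in Proposition~\ref{prop:goodlocal}. Choose them so that the product is $1$.

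\emph{Step 2: the sign and the prime $q_0$.} Let $j\in\{0,1\}$ have the parity of $\nu$, which is also that of $l_0$. Define
\[
\varepsilon=\prod_{p\in S}\Bigl[(y_0c_p^j,x_p)_p\prod_{\pp\mid p}(\alpha_p,\tau)_\pp^j\Bigr].
\]
Let $Q_0$ be a high power of the product of the primes in $S$. Choose a unit $P_0$ modulo $Q_0$ with $P_0\equiv3\pmod4$, and with $P_0\not\equiv1\pmod p$ for all odd $p\in S$. We require that $\varepsilon u_Sq_0P_0$ approximate $u'x_p$ for each $p\in S$. This prescribes the class of $q_0$ modulo $Q_0$, and that class determines the Legendre symbol $(y_0/q_0)$. We make the symbol equal to $1$ by choosing the quadratic character of $P_0$ modulo $p_*$. This is possible because $\ord_{p_*}y_0=1$ and $p_*\ge5$.

The field $K_0=\Q(y_0^{1/\nu})$ is totally ramified at $p_*$ and has degree $\nu<p_*-1$. So its only roots of unity are $\pm1$. Taking the norm of $y_0^{1/\nu}$ shows that a subfield of degree $i$ is $\Q(y_0^{1/i})$, and this is Galois only if $i\le2$. Our class modulo $Q_0$ therefore acts trivially on $K_0\cap\Q(\zeta_{Q_0})$. By Chebotarev's theorem, the class contains a prime $q_0$ modulo which $y_0$ is a $\nu$th power.

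Since $l_0\in\nu\widehat\Z^\times$, and the norm is surjective on units modulo $q_0$, there is a unit $\alpha_0$ modulo $q_0$ with
\begin{equation}\label{eq:q0}
y_0(\beta^n\Nm\alpha_0)^{l_0}\equiv1\pmod{q_0}.
\end{equation}

\emph{Step 3: ten candidates for $\mu$.} Every ray class of $K$ contains infinitely many primes of degree one. Together with weak approximation, this gives $\mu_1,\dots,\mu_{10}\in K$ with the following properties. Each $\mu_i$ is close to $\mu_p$ for $p\in S$, and is congruent to $u'\tau/\alpha_0$ modulo $q_0$. Away from $S$, its ideal is a prime $\qq_i$ of degree one. The norms $q_i$ are distinct. We take them so large that $u'\tau\not\equiv\varepsilon u_Sq_0\pmod{\qq_i}$; these two numbers differ because $\tau$ is a unit at $q_0$.

Let $\alpha_i$ and $c_i$ be the values of $\alpha$ and $c$ given by \eqref{eq:ansatz} with $\mu=\mu_i$. By prescribing $P$ modulo $q_i^2$, we can arrange that $\ord_{\qq_i}(u'\tau-u)=1$ and that $\alpha_i$ has any given nonzero residue modulo $\qq_i$. Then $P\not\equiv0,1\pmod{q_i}$. We choose the residue so that
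\begin{equation}\label{eq:qi}
y_0c_i^{l_0}\equiv\alpha_i\pmod{\qq_i}.
\end{equation}

To see that this can be done, note that $c_i/\alpha_i$ equals $\beta^n$ if $e=1$. If $e=2$, it is congruent to $\beta^nu'(\bar\tau-\tau)/\bar\mu_i$. In both cases its residue does not depend on our choice. So \eqref{eq:qi} asks that $\alpha_i^{1-l_0}$ have the given value $y_0(c_i/\alpha_i)^{l_0}$. If $\nu$ is even, every value is attained. If $\nu$ is odd, every square is attained, and the given value is a square by \eqref{eq:spin}.

\emph{Step 4: the prime $P$.} The numbers $\gamma_i=\beta^n\Nm(u'\tau/\mu_i)$ are multiplicatively independent, because $q_i$ occurs only in $\gamma_i$. Also $c_i\equiv\gamma_i\pmod P$. Apply Lemma~\ref{lem:artin} with $Q=Q_0\prod_{i=1}^{10}q_i^2$ and the class prescribed in Steps 2 and 3. We obtain a large prime $P$ and an index $i$ such that $c=c_i$ generates $\F_P^\times/\{\pm1\}$. Put $\alpha=\alpha_i$.

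We claim that $y_0c^j$ is a square modulo $P$. Multiply the product formula for $(y_0c^j,x_0)$ over $\Q$ by the $j$th power of the product formula for $(\alpha,\tau)$ over $K$. The contributions are as follows.
\begin{itemize}
\item The primes in $S$ contribute $\varepsilon$.
\item The infinite places contribute $\varepsilon$. Indeed $y_0<0$, and if $j=1$ then $K$ is imaginary and $c>0$.
\item At $q_0$, the elements $\alpha,\tau$ are units, and $y_0c^j$ is a square by \eqref{eq:q0}. The contribution is $1$.
\item Let $p\notin S\cup\{q_0,P\}$. If $p\nmid c$, all entries are units. If $p\mid c$, then $\alpha$ is divisible by exactly one prime $\pp$ above $p$. This prime has degree one, and $x_0\equiv\tau\pmod\pp$. The two symbols cancel.
\end{itemize}
What remains is the Legendre symbol of $y_0c^j$ modulo $P$. This proves the claim.

\emph{Step 5: the exponent.} The odd number $(P-1)/2$ has only large prime factors. So we may choose an arbitrarily large $l$ that is congruent to $l_0$ modulo $\phi(Q_0)\prod_{i=0}^{10}(q_i-1)$ and satisfies $y_0c^l\equiv\pm1\pmod P$. Since $l\equiv j\pmod2$ and $P\equiv3\pmod4$, Step 4 shows that the sign is $+$.

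Property (1) holds if the approximations are close enough and $l$ is large enough. Property (2) concerns only $P$ and $q_0$; at $q_0$ it follows from \eqref{eq:q0}. In property (3), the first alternative holds for $\pp\ne\qq_i$, and the second holds at $\qq_i$ by \eqref{eq:qi}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

By Proposition~\ref{prop:exceptional} we may assume \eqref{eq:rank}. Take the data of Proposition~\ref{prop:data}, and consider the linear system
\begin{equation}\label{eq:final}
Z\in\cS,\qquad f_Z(\tau)=\alpha,\qquad f_Z(x_0)=y .
\end{equation}

For $p\in S$, the system has a solution over $\Z_p$ congruent to $Z_p$, by \eqref{eq:near}. For $p\notin S$ we check the congruence in Lemma~\ref{lem:interp}. At most one of $x_0$ and $\pi(x_0)$ is divisible by $p$. If $p\mid x_0$, the congruence is property (2).

Suppose $p\mid\pi(x_0)$. Since $p\nmid\beta d_\pi$, exactly one prime $\pp$ above $p$ divides $\tau-x_0$. Its completion is $\Q_p$, and $\ord_p\pi(x_0)=\ord_\pp(\tau-x_0)$. The required congruence is $y\equiv\alpha\pmod{\tau-x_0}$ at $\pp$. It follows from property (3), since $\alpha$ divides $y$.

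A linear system that is solvable over every $\Z_p$ is solvable over $\Z$, and its integer solutions are dense among its solutions over $\prod_{p\in S}\Z_p$. So \eqref{eq:final} has an integer solution $Z$ with $Z\equiv Z_p\pmod p$ for all $p\in S$.

Put $\zeta=\pi(\theta)^l(u'\theta-u)^{-1}$ and $Y=Y_1\zeta$, as in \eqref{eq:Y}. We have
\[
\det\pi(\theta)=c,\qquad \det(u'\theta-u)=u'^{\,n}y=\delta c^l .
\]
Hence $\delta\det\zeta=1$. We now apply Proposition~\ref{prop:integral} at each prime.

Suppose $p\nmid ss'\Phi\Phi'c$. Then $\pi(\theta)$ and $u'\theta-u$ have unit determinants, so case (1) applies. This includes the primes of $S$ of type (A). At the primes of $S$ of type (B), case (2) applies by Definition~\ref{defn:local}.

There remain the primes $p\notin S$ dividing $c$. At such a prime there is no fixed root. By property (3), the only common root of $f$ and $\pi$ modulo $p$ is the residue $\rho$ of $x_0$. At the corresponding prime $\pp$ we have
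\[
\ord_\pp f(\tau)=\ord_\pp(\tau-x_0)>0,\qquad \ord_\pp f(x_0)=l\cdot\ord_\pp(\tau-x_0).
\]
Since $l\ge2$, the quotient $(f(\tau)-f(x_0))/(\tau-x_0)$ is a unit. Thus $\rho$ is a simple root, and case (2) applies.

It follows that $Y\in\SL_n(\Z)$. Since $\zeta$ commutes with $Z$, equation \eqref{eq:Y1} gives $YZY^{-1}=A^{-1}Z$. Therefore $A=[Z,Y]$. \qed

\section{Concluding remarks}\label{sec:final}

\begin{enumerate}
\item \emph{The case $n=3$.} This paper does not decide it. The space $\cS$ then has dimension one, which is too small for the two interpolation conditions in \eqref{eq:final}.
\item \emph{Other rings.} Some arithmetic input, such as that of Section~\ref{sec:global}, cannot be avoided. The group $\SL_n(\C[t])$ has infinite commutator width \cite{DV}, so no proof of Theorem~\ref{thm:main} can apply to all Euclidean rings.
\end{enumerate}

\appendix

\section{Rank one perturbations of scalars}\label{app}

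\begin{prop}\label{prop:exceptional}
Let $n\ge4$ and $A\in\SL_n(\Z)$, with $\rank(A-\lambda)\le1$ for some $\lambda\in\C$. Then $A$ is a commutator in $\SL_n(\Z)$.
\end{prop}

\begin{proof}
The eigenvalue $\lambda$ has multiplicity greater than $n/2$, so it is rational and equals $\pm1$. Conjugation by $\GL_n(\Z)$ preserves the set of commutators. We may therefore assume that
\[
A=\begin{pmatrix}\lambda^{n-1}&j\\0&\lambda\end{pmatrix}\oplus\lambda1_{n-2},\qquad j\in\Z .
\]
If $\lambda=1$, then $A=[1+jE_{13},1+E_{32}]$, where the $E_{ab}$ are matrix units. Let $\lambda=-1$. The matrices
\[
C_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad C_2=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad C_3=C_1C_2
\]
anticommute in pairs and have determinants $-1,-1,1$.

Suppose $n$ is odd. Determinants can then be corrected by the scalar $-1$, so it suffices to work in $\GL_n(\Z)$. Since $-1_2=[C_1,C_2]$, it suffices to treat the leading $3\times3$ block. After a further conjugation, $j\in\{0,1\}$. The matrix $\operatorname{diag}(1,-1,-1)$ is the commutator of a diagonal sign matrix and a cyclic permutation matrix. This is the case $j=0$. Both factors preserve the lattice of vectors with even coordinate sum. On that lattice, the eigenvectors of $\operatorname{diag}(1,-1,-1)$ span a sublattice of index two. So restriction gives the case $j=1$.

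Suppose $n$ is even. Form a pair $(X_0,Y)$ as a direct sum of $n/2$ pairs of $2\times2$ matrices. If $n/2$ is even, take every pair to be $(C_1,C_2)$. If $n/2$ is odd, take $(C_1,C_2)$, $(C_3,C_2)$, $(C_1,C_3)$, followed by copies of $(C_1,C_2)$. Then $X_0,Y\in\SL_n(\Z)$ and $[X_0,Y]=-1$.

Let $U$ have the block $j\left(\begin{smallmatrix}1&1\\0&0\end{smallmatrix}\right)$ in block position $(1,2)$ and zeros elsewhere. Then
\[
[(1+U)X_0,Y]=-(1+U-YUY^{-1}).
\]
The only block of $U-YUY^{-1}$ that can be nonzero is $j\left(\begin{smallmatrix}1&1\\-1&-1\end{smallmatrix}\right)$, in position $(1,2)$. So $U-YUY^{-1}$ is $j$ times a primitive integer matrix of rank one and square zero. Hence this commutator is conjugate to $A$ in $\GL_n(\Z)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGKS} N. Avni, T. Gelander, M. Kassabov and A. Shalev, \emph{Word values in $p$-adic and adelic groups}, Bull. Lond. Math. Soc. \textbf{45} (2013), 1323--1330.

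\bibitem{AM} N. Avni and C. Meiri, \emph{Words have bounded width in $\SL(n,\Z)$}, Compos. Math. \textbf{155} (2019), 1245--1258.

\bibitem{CK} D. Carter and G. Keller, \emph{Bounded elementary generation of $\SL_n(\cO)$}, Amer. J. Math. \textbf{105} (1983), 673--687.

\bibitem{CW} G. Cooke and P. J. Weinberger, \emph{On the construction of division chains in algebraic number rings, with applications to $\SL_2$}, Comm. Algebra \textbf{3} (1975), 481--524.

\bibitem{DV} R. K. Dennis and L. N. Vaserstein, \emph{On a question of M. Newman on the number of commutators}, J. Algebra \textbf{118} (1988), 150--161.

\bibitem{Ek} T. Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. \textbf{40} (1991), 53--59.

\bibitem{GMS} A. Ghosh, C. Meiri and P. Sarnak, \emph{Commutators in $\SL_2$ and Markoff surfaces I}, arXiv:2110.11030.

\bibitem{GM} R. Gupta and M. R. Murty, \emph{A remark on Artin's conjecture}, Invent. Math. \textbf{78} (1984), 127--130.

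\bibitem{Ha} M. L. J. Hautus, \emph{Controllability and observability conditions of linear autonomous systems}, Indag. Math. \textbf{31} (1969), 443--448.

\bibitem{HSVZ} R. Hazrat, A. Stepanov, N. Vavilov and Z. Zhang, \emph{Commutator width in Chevalley groups}, arXiv:1206.2128.

\bibitem{HB} D. R. Heath-Brown, \emph{Artin's conjecture for primitive roots}, Quart. J. Math. Oxford (2) \textbf{37} (1986), 27--38.

\bibitem{LR} T. J. Laffey and R. Reams, \emph{Integral similarity and commutators of integral matrices}, Linear Algebra Appl. \textbf{197/198} (1994), 671--689.

\bibitem{LM} C. G. Latimer and C. C. MacDuffee, \emph{A correspondence between classes of ideals and classes of matrices}, Ann. of Math. (2) \textbf{34} (1933), 313--316.

\bibitem{LOST} M. W. Liebeck, E. A. O'Brien, A. Shalev and P. H. Tiep, \emph{The Ore conjecture}, J. Eur. Math. Soc. \textbf{12} (2010), 939--1008.

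\bibitem{Ne} M. Newman, \emph{Unimodular commutators}, Proc. Amer. Math. Soc. \textbf{101} (1987), 605--609.

\bibitem{PS} B. Poonen and M. Stoll, \emph{The Cassels--Tate pairing on polarized abelian varieties}, Ann. of Math. (2) \textbf{150} (1999), 1109--1149.

\bibitem{Sh} A. Shalev, \emph{Commutators, words, conjugacy classes and character methods}, Turkish J. Math. \textbf{31} (2007), suppl., 131--148.

\bibitem{St} A. Stasinski, \emph{Similarity and commutators of matrices over principal ideal rings}, Trans. Amer. Math. Soc. \textbf{368} (2016), 2333--2354.

\bibitem{Th} R. C. Thompson, \emph{Commutators in the special and general linear groups}, Trans. Amer. Math. Soc. \textbf{101} (1961), 16--33.

\bibitem{Wo} W. M. Wonham, \emph{On pole assignment in multi-input controllable linear systems}, IEEE Trans. Automat. Control \textbf{12} (1967), 660--665.

\end{thebibliography}

\end{document}
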